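\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\PP{\mathbf P}
\def\F{\mathcal F}
\def\Pcal{\mathcal P}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}}

\title[Mixing for the stochastic KdV and BO equations on the line]{Mixing for the weakly damped stochastic Korteweg--de Vries and Benjamin--Ono equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}:
We consider the Korteweg--de Vries (KdV) and Benjamin--Ono (BO) equations on the real line, with a linear damping of arbitrary positive size and an additive force which is white in time. By a coupling argument, we prove that there is exactly one stationary measure on $H^2(\R)$ and that it attracts the laws of all solutions. The rate is exponential for KdV and at least $\exp(-c\sqrt t)$ for BO. The noise may be very degenerate: one Brownian motion, with a suitable profile supported in an arbitrarily small interval, is enough.

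\section*{Introduction}

The KdV and BO equations describe long waves of small amplitude which travel in one direction. The first arises in shallow water and in plasmas, the second at the interface of two fluids when one of them is deep. Adding friction and a random source gives
\begin{equation}\label{eq}
du+(Lu+\alpha u+uu_x)\,dt=f\,dt+\sum_j\sigma_j\,d\beta_j,\qquad x\in\R .
\end{equation}
Here $u$ is real valued, $\alpha>0$, and the $\beta_j$ are independent Brownian motions. We have $L=\partial_x^3$ for KdV and $L=\mathcal H\partial_x^2$ for BO, where $\mathcal H$ is the Hilbert transform. We ask whether the statistics of $u$ at large times depend on the initial state.

The Cauchy problem for the stochastic KdV equation on the line was solved by de Bouard and Debussche \cite{dBD}. Ekren, Kukavica and Ziane \cite{EKZ} proved that the damped equation has a stationary measure. To our knowledge, its uniqueness for small $\alpha$ has remained open, even for non-degenerate noise. More is known on the circle. Glatt-Holtz, Martinez and Richards \cite{GMR} proved uniqueness when sufficiently many modes are forced, and exponential mixing when $\alpha$ is large. Chen, Xiang, Zhang and Zhao \cite{CXZZ} obtained exponential mixing for a bounded, localized noise. For the weakly damped BO equation we know of no uniqueness result. That equation is quasilinear, in the sense that its flow is not uniformly continuous on bounded sets \cite{KT}.

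In unbounded domains, mixing under white noise has been proved for the Ginzburg--Landau equation \cite{NZ}, for the Schr\"odinger equation with large damping \cite{NS}, and recently by Nersesyan and Pan \cite{NP} for the Schr\"odinger equation on the line with arbitrary damping. The rate in \cite{NP} is polynomial, and both \cite{NZ} and \cite{NP} require a large number of forced modes.

We prove uniqueness and mixing for both equations \eqref{eq}, for every $\alpha>0$. Our condition on the noise involves neither $\alpha$ nor the size of the force.

The starting point is the idea used by Debussche and Odasso \cite{DO} for the weakly damped Schr\"odinger equation on an interval. One drives a second solution by a slightly shifted noise and removes the shift by Girsanov's theorem and a maximal coupling. The distance between the two solutions then has to contract only on average, and the invariants of the undamped equation control the periods during which it grows. In \cite{DO} the contraction comes from a Foias--Prodi estimate for the unforced modes. Here the spectrum of $L$ is continuous and almost nothing is forced, so we need a substitute. Local smoothing \cite{Kato,Ponce} shows that the linearized flow contracts outside a finite dimensional space. That space is then treated by a shift of the noise.

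The cancellation of a compact defect by a finite dimensional control comes from Kuksin, Nersesyan and Shirikyan \cite{KNS}. It was adapted to dispersive equations with bounded noise in \cite{CXZ,CXZZ}, and to Gaussian noise by Liu and Lu \cite{LL} and by Liu, Lu and Shi \cite{LLS}. The last paper is the closest to ours in method. It also follows the logarithm of the distance, and it gives polynomial mixing for the cubic Schr\"odinger equation on the three-dimensional torus. Its criterion assumes compact Lyapunov sets and continuity of the defect in operator norm. We use neither assumption. We replace the first by a family of bounded weights, and the second by the energy method for weakly convergent sequences, which is familiar from the theory of attractors \cite{Gh,Rosa}. The use of the KdV invariants as stochastic Lyapunov functionals follows \cite{GMR}. The exponential rate is obtained because a suitable root of one of them has Gaussian tails, while its square dominates the growth rate of the distance. The propagation of the noise through the nonlinearity rests on the roughness of Brownian paths, as in \cite{MP,HM}.

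Section 1 contains the notation and the main theorem. In Section 2 we deduce the theorem from several intermediate results, which are proved in Sections 3, 4 and 5. Section 6 treats the examples.

\section{Notation and main result}

We write $\ip{\cdot,\cdot}$ and $\norm\cdot$ for the scalar product and norm of $L^2=L^2(\R)$, $\norm\cdot_s$ for the norm of $H^s=H^s(\R)$, and $|\cdot|_\infty$ for the supremum norm. We set $H^\infty=\bigcap_sH^s$. The symbol of $\mathcal H$ is $-i\,\mathrm{sgn}\,\xi$. In both cases $L$ is skew-adjoint.

The family $(\sigma_j)$ is finite or countable. We assume that
\begin{equation}\label{H1}
\sigma_j\in H^\infty,\qquad \sum_j\norm{\sigma_j}_5^2<\infty,\qquad f\in\overline{\mathrm{span}\{\sigma_j\}}^{\,H^5}.
\end{equation}
Let $\mathcal V$ be the smallest linear space which contains the $\sigma_j$ and is stable under all the maps $g\mapsto(\sigma_jg)_x$. Our non-degeneracy assumption is that there is a non-empty open interval $\mathcal O$ such that
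\begin{equation}\label{H2}
\text{every $\psi\in L^2$ orthogonal to $\mathcal V$ vanishes almost everywhere on $\mathcal O$.}
\end{equation}
This is clearly true if the closed span of the $\sigma_j$ in $L^2$ contains $L^2(\mathcal O)$. It can also hold with a single profile.

\begin{Lemma}\label{ex}
Condition \eqref{H2} holds if $\sigma_1(x)=b/\cosh((x-x_0)/\ell)$ with $b\ne0$ and $\ell>0$. Moreover, for every bounded open interval $\mathcal O$ there is $\sigma\in C^\infty(\R)$, supported in $\overline{\mathcal O}$, such that \eqref{H2} holds if $\sigma_1=b\sigma$ with $b\neq0$. In both cases the other $\sigma_j$ may be zero.
\end{Lemma}

We set $z(t)=tf+\sum_j\sigma_j\beta_j(t)$ and solve the equation path by path. For any continuous path $z$ in $H^5$ with $z(0)=0$, the function $v=u-z$ has to satisfy
$$
v_t+Lv+\alpha v+vv_x=-(zv)_x-zz_x-(L+\alpha)z,\qquad v(0)=u_0 .
$$
The classical energy method (\cite{BS}, and \cite{ABFS} for BO) applies to this equation. For $u_0\in H^2$ it gives a unique maximal solution, continuous with values in $H^2$ and depending continuously on $(u_0,z)$. The solution can cease to exist only if $\norm u_2$ becomes unbounded. It stays in $H^\infty$ if $u_0\in H^\infty$ and $z$ is continuous in $H^\infty$. It satisfies
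\begin{equation}\label{E1}
\tfrac d{dt}\norm v_2\le C(|u_x|_\infty+\norm z_5)\norm v_2+C\norm z_5(1+\norm z_5).
\end{equation}
If $\tilde u=\tilde v+\tilde z$ is a second solution, $r=\tilde v-v$ and $\vartheta=\tilde z-z$, then
\begin{equation}\label{E2}
\tfrac d{dt}\norm r\le\tfrac12(|u_x|_\infty+|\vartheta_x|_\infty)\norm r+C(1+\norm u_2+\norm\vartheta_5)\norm\vartheta_5 .
\end{equation}
No norm of $\tilde u$ appears in \eqref{E2}, because $\tilde u=u+r+\vartheta$ and $\int r^2r_x=0$.

By Proposition \ref{lyap} below, the solutions of \eqref{eq} are almost surely global. They define a Markov semigroup $(\Pcal_t)$ on $H^2$. For probability measures on $H^2$ and $0\le s<2$ we set
$$
\norm{\mu-\nu}_{*,s}=\sup\Big|\int\varphi\,d\mu-\int\varphi\,d\nu\Big|,
$$
where the supremum is over all $\varphi:H^s\to[-1,1]$ with Lipschitz constant at most $1$. Three exponents are used throughout:
$$
(k,p,\gamma)=(14/3,\,2,\,1)\ \text{ for KdV},\qquad (k,p,\gamma)=(10,\,4,\,1/2)\ \text{ for BO}.
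$$

\begin{Theorem}\label{main}
Let $\alpha>0$ and assume \eqref{H1} and \eqref{H2}. Then $(\Pcal_t)$ has a unique stationary probability measure $\nu$ on $H^2$, and all the moments of $\norm u_2$ under $\nu$ are finite. For each $s\in[0,2)$ there are $c,C>0$ such that, for every probability measure $\mu$ on $H^2$ and every $t\ge0$,
\begin{equation}\label{rate}
\norm{\Pcal_t^*\mu-\nu}_{*,s}\le Ce^{-ct^\gamma}\Big(1+\int\norm u_2\,d\mu(u)\Big).
\end{equation}
\end{Theorem}

\begin{Remark}
No weighted norm of the initial data or of the noise is assumed to be finite. If the $\sigma_j$ span a dense subspace of $H^5$, then $f\in H^5$ is arbitrary.
\end{Remark}

\begin{Remark}
The phase space is $H^2$, as in \cite{GMR,NP}. We do not treat the larger space $H^1$ used in \cite{EKZ}. We do not know whether the rate for BO is in fact exponential.
\end{Remark}

\section{Proof of Theorem \ref{main}}

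Let $\Omega$ be the space of continuous paths $[0,1]\to H^5$ which vanish at $0$, with the supremum norm $\norm\cdot_\Omega$. Let $\PP$ be the law of $z$ on $\Omega$. We write $S(u_0,z)=u(1)$ when the solution exists on $[0,1]$, and $S(u_0,z)=0$ otherwise.

\subsection{A Foias--Prodi type estimate}

For $\phi$ in $\mathcal U=L^2(0,1;\ell^2)$ we set
$$
h[\phi](t)=\int_0^t\sum_j\phi_j(s)\sigma_j\,ds,\qquad\text{so that}\quad\norm{h[\phi]}_\Omega\le C\norm\phi_{\mathcal U}.
$$
We call $z\in\Omega$ \emph{typical} if, for almost every $t\in(0,1)$, each $\sigma_j$ is a cluster point in $H^5$ of the sequence $2^{n/2}(z(t+2^{-n})-z(t))$. The following result is proved in Section 5.

\begin{Proposition}\label{FP}
$\PP$-almost every path is typical. Let $B$ be a closed ball of $H^2$, let $\bar u_0\in B$, and let $\bar z$ be a typical path such that the solution with data $(\bar u_0,\bar z)$ exists on $[0,1]$. Then there are $\varrho>0$ and a bounded operator of finite rank $\Lambda:L^2\to\mathcal U$ such that
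$$
\norm{S(\tilde u_0,z+h[\Lambda(\tilde u_0-u_0)])-S(u_0,z)}\le e^{-\alpha/2}\norm{\tilde u_0-u_0}
$$
whenever $u_0,\tilde u_0\in B$ and $\norm{u_0-\bar u_0}$, $\norm{\tilde u_0-u_0}$, $\norm{z-\bar z}_\Omega$ are less than $\varrho$.
\end{Proposition}

\subsection{A priori estimates}

The results of this subsection are proved in Section 4.

\begin{Lemma}\label{stab}
Given $M,T>0$, there are $\eta,C>0$ with the following property. Let $u$ be a solution on $[0,T]$ with $\norm{u(t)}_2+\norm{z(t)}_5\le M$. Let $\norm{\tilde u_0}_2\le M$ and
$$
d:=\norm{\tilde u_0-u_0}+\sup_{[0,T]}\norm{\tilde z-z}_5\le\eta.
$$
Then the solution $\tilde u$ with data $(\tilde u_0,\tilde z)$ exists on $[0,T]$, and on this interval
$$
\norm{\tilde u}_2\le C,\qquad\norm{\tilde u-u}\le Cd,\qquad|\tilde u_x-u_x|_\infty\le Cd^{1/4}.
$$
\end{Lemma}

The equation $u_t+Lu+uu_x=0$ conserves $\norm u$ and a functional
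$$
\mathcal I(u)=\norm{u_{xx}}^2+\sum_{n\ge3}Q_n(u),
$$
where $Q_n$ is homogeneous of degree $n$. For KdV, $Q_3=-\frac53\int uu_x^2$, $Q_4=\frac5{36}\int u^4$, and there are no other terms. For BO we have $3\le n\le6$, and $Q_n$ is a finite linear combination of integrals of the following form: $n$ factors chosen among $u,u_x,u_{xx}$, carrying $6-n$ derivatives in all, are combined by products and Hilbert transforms. See \cite{ABFS}, or the formula in \cite{TV}. The coefficients play no role here.

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Choose an increasing sequence $\ell_i\ge2^i$ such that $\int_{|x|\ge\ell_i}(f^2+\sum_j\sigma_j^2)\le2^{-i}$. For $N\in\N\cup\{\infty\}$ let $\rho_N(x)=\sum_{i=1}^N\chi(x/\ell_i)$. For finite $N$ we set
$$
\Phi_N(u)=1+\mathcal I(u)+K_0\norm u^k+\int\rho_Nu^2,\qquad W_N=\Phi_N^{p/k}.
$$

\begin{Proposition}\label{lyap}
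The constant $K_0$ can be chosen so that, for all $N$,
\begin{equation}\label{coer}
1+\tfrac12\norm{u_{xx}}^2+\norm u^k+\int\rho_Nu^2\le\Phi_N(u)\le C(1+N)(1+\norm u_2)^k .
\end{equation}
The solutions of \eqref{eq} are almost surely global. Moreover, there are $q\in(0,1)$ and $K\ge1$, independent of $N$, and for each $N$ a measurable function $\zeta=\zeta(u_0,z)\ge0$, such that for every $u_0\in H^2$ we have $\E\exp(\zeta^\gamma/K)\le2$ and, almost surely,
$$
W_N(u(1))\le qW_N(u_0)+\zeta,\qquad\sup_{[0,1]}\big(W_N(u)+|u_x|_\infty\big)\le K(W_N(u_0)+\zeta).
$$
\end{Proposition}

\begin{Proposition}\label{small}
Let $N$ and $R$ be given. There is $R_1$ such that for every $\eta>0$ one can find $T\in\N$ and $\pi_0>0$ with the following property. If $W_N(u_0)+W_N(\tilde u_0)\le R$ and the two solutions are driven by the same noise, then
$$
\P\big(\norm{u(T)-\tilde u(T)}\le\eta,\ W_N(u(T))+W_N(\tilde u(T))\le R_1\big)\ge\pi_0 .
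$$
\end{Proposition}

\subsection{Sufficient conditions for mixing}

Let $W:H^2\to[1,\infty)$ be measurable. We consider three conditions.

\smallskip
(C1) There is a measurable $\zeta(u_0,z)\ge0$ such that, for all $u_0,\tilde u_0$, we have $\E\exp(\zeta(u_0,z)^\gamma/K)\le2$ and, $\PP$-almost surely,
\begin{gather*}
W(S(u_0,z))\le qW(u_0)+\zeta(u_0,z),\\
\norm{S(\tilde u_0,z)-S(u_0,z)}\le e^{K(W(u_0)+\zeta(u_0,z))}\norm{\tilde u_0-u_0}.
\end{gather*}

(C2) There is $\delta\in(0,1]$ with the following property. If $W(u_0)+W(\tilde u_0)\le R$ and $\norm{\tilde u_0-u_0}\le\delta$, there are paths $z,\tilde z$, each with law $\PP$, and events $\Gamma,\Delta$, whose joint law depends measurably on $(u_0,\tilde u_0)$, such that
\begin{gather*}
\P(\Gamma^c)\le\eps,\qquad\P(\Delta)\le\norm{\tilde u_0-u_0}^{1/2},\qquad\tilde z=z\ \text{ on }\Gamma^c\setminus\Delta,\\
\norm{S(\tilde u_0,\tilde z)-S(u_0,z)}\le e^{-\alpha/2}\norm{\tilde u_0-u_0}\ \text{ on }\Gamma\setminus\Delta .
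\end{gather*}

(C3) The conclusion of Proposition \ref{small} holds for $R$, with $W$ in place of $W_N$.

\begin{Theorem}\label{crit}
There are $R\ge2$ and $\eps\in(0,1)$, depending only on $q,K,\gamma,\alpha$, with the following property. If (C1), (C2) and (C3) hold, then there are $c,C>0$ and, for all $u_0,\tilde u_0\in H^2$, a coupling $(u_n,\tilde u_n)_{n\ge0}$ of the two solutions at integer times such that
$$
\P\big(\norm{u_n-\tilde u_n}>e^{-cn}\ \text{ or }\ W(u_n)+W(\tilde u_n)>n\big)\le C\big(W(u_0)+W(\tilde u_0)\big)^{1/4}e^{-cn^\gamma}.
$$
\end{Theorem}

This is proved in Section 3. It is important that $R$ and $\eps$ do not depend on $W$, because $N$ will be chosen after them.

\subsection{Construction of the coupling}

\begin{Proposition}\label{coup}
For all $R\ge2$ and $\eps\in(0,1)$ there is $N$ such that $W_N$ satisfies (C2).
\end{Proposition}

\begin{proof}
{\bf Step 1: a finite covering.} By \eqref{coer}, there is a closed ball $B$ of $H^2$ which contains $\{W_N\le R\}$ for all $N$. We give $B$ the $L^2$ topology. The set
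$$
\mathcal K=\Big\{u\in B:\ \int\rho_\infty u^2\le R^{k/p}\Big\}
$$
is compact. Suppose that $W_N(u^N)\le R$ along a sequence $N\to\infty$. Then $\int_{|x|\ge2\ell_i}(u^N)^2\le R^{k/p}/i$ for $N\ge i$. By Rellich's theorem and Fatou's lemma, a subsequence converges in $L^2$ to a point of $\mathcal K$. Therefore every open subset of $B$ which contains $\mathcal K$ contains $\{W_N\le R\}$ for large $N$.

Fix $\bar u_0\in\mathcal K$. Proposition \ref{FP} applies to almost every $\bar z$, hence to all the paths of some compact set $\Omega'\subset\Omega$ with $\PP(\Omega')\ge1-\eps$. We can thus find $\bar z_1,\dots,\bar z_n\in\Omega'$, with associated $\varrho_i$ and $\Lambda_i$, such that the balls with centres $\bar z_i$ and radii $\varrho_i/2$ cover $\Omega'$. Choose Lipschitz functions $\chi_i\ge0$ on $\Omega$, vanishing where $\norm{z-\bar z_i}_\Omega\ge\varrho_i$, whose sum is at most $1$ everywhere and equal to $1$ on $\Omega'$. Set $\varrho(\bar u_0)=\min_i\varrho_i$.

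Finitely many of the sets $\{u\in B:\norm{u-\bar u_0}<\varrho(\bar u_0)\}$ cover $\mathcal K$. We choose $N$ so that they cover $\{W_N\le R\}$, and we take $\delta$ smaller than all their radii. To each $u_0\in\{W_N\le R\}$ we attach the first of these sets which contains it, together with the corresponding $\chi_i$ and $\Lambda_i$.

{\bf Step 2: the shifted noise.} Let $\phi_i=\Lambda_i(\tilde u_0-u_0)$ and $h_i=h[\phi_i]$ for $i\geq1$. Let $h_0=0$ and $\chi_0=1-\sum_{i\ge1}\chi_i$. We draw $z$ with law $\PP$, and then an index $\iota$ which equals $i$ with probability $\chi_i(z)$. We set $z^*=z+h_\iota$ and $\Gamma=\{\iota\ge1\}$. Then $\P(\Gamma^c)\le\eps$. On $\Gamma^c$ we have $z^*=z$, and on $\Gamma$ Proposition \ref{FP} gives the required contraction with $z^*$ in place of $\tilde z$.

By the Cameron--Martin theorem, the law of $z+h_i$ has a density $\mathcal E_i$ with respect to $\PP$. The relative entropy is at most $\frac12\norm{\phi_i}_{\mathcal U}^2$, so Pinsker's inequality gives $\norm{\mathcal E_i-1}_{L^1(\PP)}\le\norm{\phi_i}_{\mathcal U}$. The law of $z^*$ has the density $g=\sum_{i\ge0}\chi_i(\cdot-h_i)\mathcal E_i$. Since $\sum_{i\ge0}\chi_i=1$,
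$$
\norm{g-1}_{L^1(\PP)}\le\sum_{i\ge1}\big(\norm{\phi_i}_{\mathcal U}+\mathrm{Lip}(\chi_i)\norm{h_i}_\Omega\big)\le C\norm{\tilde u_0-u_0}.
$$

{\bf Step 3: maximal coupling.} With probability $\min(1,1/g(z^*))$ we set $\tilde z=z^*$. Otherwise we draw $\tilde z$ from the normalization of $(1-g)_+\PP$, and we call this event $\Delta$. Then $\tilde z$ has law $\PP$, and $\P(\Delta)=\int(g-1)_+\,d\PP\le\norm{\tilde u_0-u_0}^{1/2}$ if $\delta$ is small enough. The $\phi_i$ range over fixed finite dimensional spaces, so $g$ can be chosen jointly measurable in $(u_0,\tilde u_0,z)$. This gives the required measurability.
\end{proof}

\subsection{Conclusion}

We take $q,K$ from Proposition \ref{lyap}, then $R,\eps$ from Theorem \ref{crit}, and then $N$ from Proposition \ref{coup}. Let $W=W_N$. Condition (C1) follows from Proposition \ref{lyap} and \eqref{E2}, and (C3) is Proposition \ref{small}. So Theorem \ref{crit} applies.

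By \eqref{coer}, $\norm u_2\le CW(u)^2$ and $W(u)^{1/4}\le C(1+\norm u_2)$. By Proposition \ref{lyap} and Minkowski's inequality,
\begin{equation}\label{mom}
\sup_{t\ge0}\E\,W(u(t))^m\le C_mW(u_0)^m,\qquad m\ge1 .
\end{equation}
Outside the event in Theorem \ref{crit}, interpolation gives $\norm{u_n-\tilde u_n}_s\le Cn^2e^{-c(1-s/2)n}$. For $t=\tau+n$ with $\tau\in[0,1)$, we apply this to the solutions issued from $u(\tau)$ and $\tilde u(\tau)$ and use \eqref{mom}. With new constants, we obtain
\begin{equation}\label{two}
\norm{\Pcal_t^*\delta_{u_0}-\Pcal_t^*\delta_{\tilde u_0}}_{*,s}\le Ce^{-ct^\gamma}(1+\norm{u_0}_2+\norm{\tilde u_0}_2).
\end{equation}

Take $u_0=0$ and $s=0$, and integrate in $\tilde u_0$ against $\Pcal_{t'}^*\delta_0$. By \eqref{mom}, the family $\Pcal_t^*\delta_0$ is Cauchy as $t\to\infty$, so it converges weakly on $L^2$ to a probability measure $\nu$. Since $\norm\cdot_2$ is lower semicontinuous on $L^2$, the measure $\nu$ is carried by $H^2$ and has all moments. The convergence therefore also holds weakly on $H^2$ endowed with the $L^2$ topology. By \eqref{E2}, $\Pcal_t$ preserves the bounded continuous functions for this topology. Hence $\nu$ is stationary.

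Integrating \eqref{two} against $\mu\otimes\nu$ gives \eqref{rate}. Finally, let $\nu'$ be any stationary measure on $H^2$ and let $\varphi$ be bounded and Lipschitz on $L^2$. By dominated convergence, $\int\varphi\,d\nu'=\int\Pcal_t\varphi\,d\nu'\to\int\varphi\,d\nu$. Thus $\nu'=\nu$, and Theorem \ref{main} is proved.

\section{Proof of Theorem \ref{crit}}

\subsection{A deviation inequality}

We use the following classical truncation argument.

\begin{Lemma}\label{dev}
Let $Y_i$ be $\F_{i+1}$-measurable, with $\E(\exp(c|Y_i|^\gamma)\,|\,\F_i)\le C$. For each $\eta>0$ there are $c',C'>0$, depending only on $c,C,\gamma,\eta$, such that
$$
\P\Big(\Big|\sum_{i<n}\big(Y_i-\E(Y_i|\F_i)\big)\Big|\ge\eta n\Big)\le C'e^{-c'n^\gamma}.
$$
\end{Lemma}

\begin{proof}
After changing $C$, we may assume that $\E(Y_i|\F_i)=0$, and it is enough to treat the upper tail. Let $Y_i'=\min(Y_i,n)$ and $\lambda=c_1n^{\gamma-1}$ with $c_1\le c/2$. Then $\lambda(Y_i')_+\le\frac c2|Y_i|^\gamma$. The inequality $e^y\le1+y+y^2e^{y_+}$ gives $\E(e^{\lambda Y_i'}|\F_i)\le1+C_1\lambda^2$. Hence the probability that $\sum_{i<n} Y_i\ge\eta n$ is at most $\exp(-\lambda\eta n+C_1\lambda^2n)+Cne^{-cn^\gamma}$. We take $c_1\le\eta/(2C_1)$.
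\end{proof}

\subsection{Definition of the coupling}

By (C1), $\E\zeta^2\le m^2$, where $m$ depends only on $K$ and $\gamma$. We set $A=4K/(1-q)$ and $R=4R_0$, where $R_0\geq1$ is so large that
$$
\frac{2Am^2}{(1-q)R_0}\le\frac\alpha{16},\qquad KR-2Km\ge\frac\alpha2,\qquad R\ge\frac{16m}{1-q}.
$$
We then choose $\eps$ such that $\alpha\eps/2+K(R\eps+2m\sqrt\eps)\le\alpha/16$. We decrease the number $\delta$ in (C2) so that $\sqrt\delta\,(1+\alpha/2)\le\alpha/16$.

Let $V=(W-R_0)_+$ and $\bar\zeta=(\zeta-(1-q)R_0)_+$. Then
$$
V(S(u_0,z))\le qV(u_0)+\bar\zeta(u_0,z),\qquad 2A\,\E\bar\zeta\le\alpha/16 .
$$
Given $(u_n,\tilde u_n)$, we write $w_n=W(u_n)+W(\tilde u_n)$, $v_n=V(u_n)+V(\tilde u_n)$ and
$$
Z_n=\Big(\log\frac\delta{\norm{u_n-\tilde u_n}}-Av_n\Big)_+\in[0,\infty].
$$
If $0<Z_n<\infty$ and $w_n\le R$, we draw $(z_n,\tilde z_n,\Gamma_n,\Delta_n)$ according to (C2). In all other cases we draw $z_n$ with law $\PP$ and take $\tilde z_n=z_n$. We then set $u_{n+1}=S(u_n,z_n)$ and $\tilde u_{n+1}=S(\tilde u_n,\tilde z_n)$.

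Let $\F_n$ be generated by the first $n$ draws. Given $\F_n$, both $z_n$ and $\tilde z_n$ have law $\PP$. So $(u_n,\tilde u_n)$ is a Markov chain and a coupling of the two solutions. We write $\zeta_n=\zeta(u_n,z_n)+\zeta(\tilde u_n,\tilde z_n)$ and define $\bar\zeta_n$ in the same way. By the Cauchy--Schwarz inequality, $\E(\exp(\zeta_n^\gamma/2K)|\F_n)\le2$.

\subsection{Contraction on average}

We define variables $D_n$ such that $Z_{n+1}\ge Z_n+D_n$. We take $D_n=0$ if $Z_n=0$, and $D_n=\alpha/4$ if $Z_n=\infty$. Assume now that $0<Z_n<\infty$.

If $w_n>R$, then $v_n\ge w_n/2$, so that $A(v_n-v_{n+1})\ge2Kw_n-A\bar\zeta_n$. The logarithm of the distance increases by at most $K(w_n+\zeta_n)$. We may therefore take
$$
D_n=KR-K\zeta_n-A\bar\zeta_n .
$$
If $w_n\le R$, we take
$$
D_n=\tfrac\alpha2\,1_{\Gamma_n}-K(R+\zeta_n)1_{\Gamma_n^c}-A\bar\zeta_n-(Z_n+\tfrac\alpha2)1_{\Delta_n}.
$$
Outside $\Delta_n$ the inequality follows from (C1), (C2) and $v_{n+1}\le v_n+\bar\zeta_n$. On $\Delta_n$ it holds because $Z_n+D_n\le0$. Moreover $\P(\Delta_n|\F_n)\le\sqrt\delta\,e^{-Z_n/2}$. Hence $Y=(Z_n+\frac\alpha2)1_{\Delta_n}$ satisfies
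$$
\E(Y|\F_n)\le\sqrt\delta\,(1+\alpha/2),\qquad\E(e^{Y/2}|\F_n)\le1+e^{\alpha/4}.
$$
By the choice of the constants, in all cases
\begin{equation}\label{drift}
\E(D_n|\F_n)\ge\tfrac\alpha4\,1_{\{Z_n>0\}},\qquad\E\big(\exp(c|D_n|^\gamma)\,|\,\F_n\big)\le C .
\end{equation}

\subsection{The number of times at which $Z$ is positive}

We apply (C3) with $\eta=\frac12\delta e^{-AR_1}$, which gives $T$ and $\pi_0$. Let $A_j$ be the event that $Z_i>0$ for some $i\in[jT,(j+1)T]$. Outside $A_j$, the two solutions are driven by the same noise during this interval and $Z_{(j+1)T}=0$. The paths $z_i$, $i\ge jT$, are independent of each other and of $\F_{jT}$. So (C3) gives
\begin{equation}\label{Aj}
\P(A_j|\F_{jT})\ge\pi_01_{\{w_{jT}\le R\}}\ge\pi_0(1-w_{jT}/R).
\end{equation}

Let $n\ge2T$ and $J=\lfloor(n-1)/T\rfloor\ge n/(2T)$. Assume first that $w_0\le(1-q)Rn/(8T)$. We have
\begin{equation}\label{wn}
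w_l\le q^lw_0+\sum_{i<l}q^{l-1-i}\zeta_i .
\end{equation}
Therefore $\sum_{j<J}w_{jT}\le RJ/4+\sum_{i<n}c_i\zeta_i$, where the $c_i$ are deterministic, $0\le c_i\le1/(1-q)$ and $\sum_i c_i\le J/(1-q)$. The conditional means of the $c_i\zeta_i$ add up to at most $RJ/8$.

We apply Lemma \ref{dev} to $c_i\zeta_i$, to $1_{A_j}$ and to $D_i$, and we use \eqref{Aj} and \eqref{drift}. Outside an event of probability at most $Ce^{-cn^\gamma}$, we get
$$
\sum_{j<J}w_{jT}\le\frac{RJ}2,\qquad\sum_{j<J}1_{A_j}\ge\frac{\pi_0J}4,\qquad\sum_{i<n}D_i\ge\frac\alpha4\#\{i<n:Z_i>0\}-\frac{\alpha\pi_0J}{64}.
$$
Each integer belongs to at most two of the intervals $[jT,(j+1)T]$, so the cardinality above is at least $\pi_0J/8$. It follows that $Z_n\ge\alpha\pi_0J/64$, and hence that $\norm{u_n-\tilde u_n}\le e^{-cn}$.

\subsection{Conclusion}

Let $w_0$ be arbitrary and let $l=\lfloor n/2\rfloor$. If $q^lw_0>1$, then $w_0^{1/4}e^{-cn^\gamma}$ is bounded below for small $c$, and there is nothing to prove. Otherwise, \eqref{wn} shows that $w_l$ and $w_n$ are at most $1+(1-q)^{-1}\max_{i<n}\zeta_i$. For any fixed $c_0>0$, they are thus at most $c_0n$ outside an event of probability $Ce^{-cn^\gamma}$. We choose $c_0$ small and apply the previous subsection to the chain started at time $l$. This proves Theorem \ref{crit}.

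\section{Proof of the a priori estimates}

\head{Proof of Lemma \ref{stab}}
As long as $\tilde u$ exists and $|\tilde u_x-u_x|_\infty\le1$, inequality \eqref{E1} gives $\norm{\tilde u}_2\le C$, and \eqref{E2} gives $\norm{\tilde u-u}\le Cd$. We also have
\begin{equation}\label{GN}
|w_x|_\infty\le C\norm w^{1/4}\norm{w_{xx}}^{3/4},
\end{equation}
so that $|\tilde u_x-u_x|_\infty\le Cd^{1/4}$. If $\eta$ is small, this is less than $1/2$, and the same is true at $t=0$. We conclude by continuity.

\head{A commutator identity}
Let $\varphi$ be bounded, with $\varphi'$ in the Schwartz class, and set $[\varphi]=\int(1+\xi^2)|\widehat{\varphi'}(\xi)|\,d\xi$. For $w\in H^\infty$,
\begin{equation}\label{comm}
\Big|2\ip{Lw,\varphi w}-c_L\int\varphi'(Dw)^2\Big|\le C[\varphi]\norm w^2,
\end{equation}
where $(c_L,D)=(3,\partial_x)$ for KdV and $(c_L,D)=(-2,|\partial_x|^{1/2})$ for BO. For KdV this is an integration by parts. For BO, we have $2\ip{Lw,\varphi w}=-\ip{w,[L,\varphi]w}$. In Fourier variables, $[L,\varphi]$ is obtained from the multiplication by $\varphi'$ by inserting in its kernel the factor
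$$
a(\xi,\xi')=\frac{\xi|\xi|-\xi'|\xi'|}{\xi-\xi'}.
$$
This factor equals $|\xi|+|\xi'|$ if $\xi\xi'\ge0$, and lies in $[0,|\xi-\xi'|]$ otherwise. In both cases $|a-2|\xi\xi'|^{1/2}|\le|\xi-\xi'|$, and Young's inequality gives \eqref{comm}.

\head{Bounds on $\Phi_N$}
Consider a term of $Q_n$, with $d$ derivatives in all, as an $n$-linear form. We put the factor with two derivatives, if there is one, in $L^2$. We give the other factors equal Lebesgue exponents, so that the reciprocals of all the exponents add up to $1$. The Hilbert transforms then act on spaces $L^r$ with $1<r<\infty$. By the H\"older and Gagliardo--Nirenberg inequalities, the form is bounded by
\begin{equation}\label{multi}
C\prod_{i=1}^n\norm{u_i}^{1-\theta_i}\norm{\partial_x^2u_i}^{\theta_i},\qquad\theta_i\in[0,1],\quad\Theta:=\sum_i\theta_i=\frac12\Big(d+\frac n2-1\Big).
\end{equation}
For KdV, $\Theta=5/4$ if $n=3$ and $\Theta=1/2$ if $n=4$. For BO, $\Theta=5/2-n/4$. In all cases
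\begin{equation}\label{scal}
\Theta<2,\qquad n-\Theta+k\Theta/2=k .
\end{equation}
By Young's inequality, we can fix $K_0\ge2$ such that $\sum_n n|Q_n(u)|\le\frac12\norm{u_{xx}}^2+\frac12K_0\norm u^k$. This gives \eqref{coer}. By homogeneity it also gives
\begin{equation}\label{damp}
\Phi_N'(u)u\ge\Phi_N(u)-1 .
\end{equation}

From now on $X=\Phi_N(u)^{1/k}$, and the constants do not depend on $N$. We have $X\ge1$, $\norm u\le X$ and $\norm{u_{xx}}\le CX^{k/2}$. Since $1/4+3k/8=p$, inequality \eqref{GN} gives
\begin{equation}\label{lip}
|u_x|_\infty\le CX^p .
\end{equation}
When $u_i=u$, the $i$-th factor in \eqref{multi} is at most $CX^{1-\theta_i+k\theta_i/2}$. These exponents are at least $1$, and by \eqref{scal} their sum is $k$. So replacing one factor by a fixed function $g$ saves at least one power of $X$. With $[g]_N^2=\norm g_2^2+\int\rho_Ng^2$, we obtain
\begin{equation}\label{der}
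|\Phi_N'(u)g|\le CX^{k-1}[g]_N,\qquad|\Phi_N''(u)(g,g)|\le CX^{k-2}[g]_N^2 .
\end{equation}
The choice of the $\ell_i$ ensures that $[f]_N^2+\sum_j[\sigma_j]_N^2\le C$ and $[\rho_N]\le C\sum_i\ell_i^{-1}\le C$. Since $\mathcal I$ and $\norm\cdot$ are conserved, \eqref{comm} gives, for $u\in H^\infty$,
\begin{align}
|\Phi_N'(u)(Lu+uu_x)|&=\Big|2\ip{Lu,\rho_Nu}-\frac23\int\rho_N'u^3\Big|\notag\\
&\le C\big(\norm u\norm u_2+\norm u^{11/4}\norm{u_{xx}}^{1/4}\big)\le CX^{k-1}.\label{flux}
\end{align}
The last inequality uses $k\ge30/7$.

\head{Proof of Proposition \ref{lyap}}
Assume first that $u_0\in H^\infty$ and that the noise has been mollified in $x$. It\^o's formula, together with \eqref{damp}, \eqref{der} and \eqref{flux}, gives
$$
d\Phi_N\le(-\alpha\Phi_N+CX^{k-1})\,dt+dM_0,\qquad d\ip{M_0}\le CX^{2k-2}dt,
$$
up to the explosion time, where $M_0$ is a local martingale. Since $y\mapsto y^{1/k}$ is concave, it follows that
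\begin{equation}\label{ito}
dX\le\Big(-\frac\alpha kX+C\Big)dt+dM,\qquad d\ip M\le C\,dt .
\end{equation}
In particular there is no explosion. We multiply by $e^{\alpha t/k}$ and integrate, using an integration by parts for the stochastic integral. This yields
$$
\zeta_0:=\sup_{t\in[0,1]}\big(X(t)-e^{-\alpha t/k}X(0)\big)_+\le C+2\sup_{[0,1]}|M| .
$$
By the exponential martingale inequality, $\E\exp(\zeta_0^2/C)\le2$ for a constant $C$ independent of $u_0$ and $N$. By continuous dependence and Fatou's lemma, the same bound holds for $u_0\in H^2$ and the original noise, with the supremum restricted to the interval of existence. So the solution exists on $[0,1]$ almost surely, and it is global by iteration.

Let $q=e^{-\alpha/k}$ and $\zeta=(1-q)^{1-p}\zeta_0^p$. By convexity, $X(1)^p\le qX(0)^p+\zeta$ and $\sup_{[0,1]}X^p\le2^{p-1}(X(0)^p+\zeta)$. Since $W_N=X^p$ and $p\gamma=2$, the proposition follows from \eqref{lip}.

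\head{Proof of Proposition \ref{small}}
Let $W_N(u_0)\le R$, and let $u^0$ be the solution for the path $z=0$. By \eqref{ito} with $M=0$, it is bounded in $H^2$ on $[0,\infty)$, by a constant depending only on $R$. Also $\norm{u^0(t)}=e^{-\alpha t}\norm{u_0}$. Hence \eqref{GN} gives $\int_0^\infty|u^0_x|_\infty\,dt\le C(R)$.

Choose $T$ so that $\norm{u^0(T)}\le\eta/4$ for all such $u_0$. By Lemma \ref{stab}, there is $\eta'\in(0,1/T]$ such that $\sup_{[0,T]}\norm z_5\le\eta'$ implies
$$
\norm{u(T)}\le\eta/2,\qquad\int_0^T|u_x|_\infty\,dt\le C(R)+1 .
$$
Then \eqref{E1} bounds $\norm{u(T)}_2$ by a constant which depends on $R$ but not on $T$ or $\eta$. With \eqref{coer}, this defines $R_1$. The same bounds hold for $\tilde u$.

The support of the Gaussian law of $z$ is the translate by $t\mapsto tf$ of the closure of the Cameron--Martin space. By \eqref{H1} it contains the zero path. So the event $\sup_{[0,T]}\norm z_5\le\eta'$ has a probability $\pi_0>0$.

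\section{Proof of the Foias--Prodi type estimate}

\head{The linear equation}
Let $w\in C([0,1];H^{7/4})$. Then $w$ and $w_x$ are continuous and tend to $0$ as $|x|\to\infty$, uniformly in $t$. For bounded $b$ and $g\in L^2(0,1;L^2)$, consider
\begin{equation}\label{gen}
y_t+Ly+wy_x+by=g .
\end{equation}
If $y\in L^\infty(0,1;L^2)$ is a solution, then by Friedrichs' lemma its mollification in $x$ solves \eqref{gen} with an error tending to $0$ in $L^2(0,1;L^2)$. This justifies the $L^2$ energy and duality identities, and gives uniqueness and continuity in time. Existence follows by regularizing the coefficients. So \eqref{gen} is well posed in $L^2$, forward and backward in time.

We multiply the mollified equation by $\tanh(x-a)$ times the mollified solution, integrate, and use \eqref{comm}. In the limit we obtain the local smoothing estimate
\begin{equation}\label{kato}
\sup_{a\in\R}\int_0^1\int_{|x-a|\le1}(Dy)^2\,dx\,dt\le C\Big(\sup_t\norm{y(t)}^2+\int_0^1\norm g^2dt\Big),
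\end{equation}
where $C$ depends only on the supremum norms of $w$, $w_x$ and $b$.

We are mainly interested in the equation
\begin{equation}\label{lin}
y_t+Ly+\alpha y+(wy)_x=g,\qquad y(0)=y_0,
\end{equation}
for which
\begin{equation}\label{en}
\norm{y(1)}^2=e^{-2\alpha}\norm{y_0}^2+\int_0^1e^{-2\alpha(1-t)}\Big(2\ip{g,y}-\int w_xy^2\,dx\Big)dt .
\end{equation}

\begin{Lemma}\label{weak}
Let $w^n\to w$ in $C([0,1];H^{7/4})$ and $g^n\to g$ in $L^2(0,1;L^2)$. Let $\norm{y_0^n}=1$ and $y_0^n\to y_0$ weakly in $L^2$. Then the corresponding solutions of \eqref{lin} satisfy
$$
\lim_n\norm{y^n(1)}^2=\norm{y(1)}^2+e^{-2\alpha}(1-\norm{y_0}^2).
$$
\end{Lemma}

\begin{proof}
The sequence $y^n$ is bounded in $L^\infty(0,1;L^2)$ and, by uniqueness, converges weak-$*$ to $y$. Let $\varphi\in C_c^\infty(\R)$. The commutator $[D,\varphi]$ is bounded on $L^2$, so \eqref{kato} shows that $\varphi y^n$ is bounded in $L^2(0,1;H^{1/2})$. By the equation, $\varphi y^n_t$ is bounded in $L^2(0,1;H^{-3})$. The Aubin--Lions lemma gives $\varphi y^n\to\varphi y$ in $L^2(0,1;L^2)$. Since $w^n_x\to w_x$ uniformly and $w_x$ is uniformly small for large $|x|$, the time integral in \eqref{en} for $y^n$ converges to the one for $y$.
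\end{proof}

\head{Typical paths}
Fix $t\in(0,1)$. Up to a term which tends to $0$, the variables $2^{n/2}(z(t+2^{-n})-z(t))$ all have the law of $\sum_j\sigma_j\beta_j(1)$. The support of this law contains each $\sigma_j$. By Fatou's lemma, the sequence visits a given neighbourhood of $\sigma_j$ infinitely often with positive probability. By Blumenthal's zero--one law, this probability is $1$. Fubini's theorem then shows that almost every path is typical.

In the rest of the section, $u=v+z$ denotes the solution with data $(\bar u_0,\bar z)$, and we write $z$ for $\bar z$. For $w=u$ and $g=\sum_j\phi_j\sigma_j$, we write the solution of \eqref{lin} at time $1$ as $\mathcal Jy_0+\mathcal A\phi$.

\begin{Lemma}\label{dense}
The range of $\mathcal A:\mathcal U\to L^2$ is dense.
\end{Lemma}

\begin{proof}
Let $\psi_1$ be orthogonal to the range, and let $\psi\in C([0,1];L^2)$ solve
\begin{equation}\label{adj}
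\psi_t+L\psi+u\psi_x-\alpha\psi=0,\qquad\psi(1)=\psi_1 .
\end{equation}
Then $\ip{\mathcal A\phi,\psi_1}=\int_0^1\sum_j\phi_j\ip{\sigma_j,\psi}\,dt$. So every $\sigma_j$ belongs to
$$
\mathcal N=\{g\in H^\infty:\ \ip{\psi(t),g}=0\text{ for all }t\in[0,1]\}.
$$
Note that $\psi$ is Lipschitz in time with values in $H^{-3}$.

{\bf Step 1: time regularity.} We show that $t\mapsto\ip{\psi,(gv)_x}$ is absolutely continuous for every $g\in H^\infty$. We have $v_t=-Lv+F$, where $F=-Lz-\alpha u-uu_x$ is bounded in $H^1$. If $v^\epsilon$ and $F^\epsilon$ are mollifications in $x$, then
$$
\frac d{dt}\ip{\psi,(gv^\epsilon)_x}=\ip{\psi,\partial_x[L,g]v^\epsilon}+\ip{\psi,\alpha(gv^\epsilon)_x+(u(gv^\epsilon)_x)_x+(gF^\epsilon)_x}.
$$
The last term is bounded uniformly in $t$ and $\epsilon$. For BO the same is true of the first term on the right, because $|a(\xi,\xi')|\le|\xi|+|\xi'|$ shows that $[L,g]$ maps $H^2$ into $H^1$. For KdV, this term is $-3\ip{g'\psi_x,v^\epsilon_{xx}}$ plus a uniformly bounded quantity. By \eqref{kato},
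$$
\int_0^1\norm{g'\psi_x}^2dt\le C\sum_{n\in\mathbb Z}\sup_{[n,n+1]}|g'|^2\le C\norm g_2^2 .
$$
In both cases the derivative is bounded in $L^2(0,1)$ uniformly in $\epsilon$, which proves the claim.

{\bf Step 2: $\mathcal V\subset\mathcal N$.} Let $g\in\mathcal N$. Differentiating $\ip{\psi,g}=0$ gives
$$
G(t)+\ip{\psi(t),(z(t)g)_x}=0,\qquad G=\ip{\psi,(L+\alpha)g+(gv)_x}.
$$
By Step 1, $G$ is differentiable almost everywhere. Fix a time $t$ at which $G$ is differentiable and the property defining a typical path holds. As $s\downarrow0$,
\begin{align*}
\ip{\psi(t+s),((z(t+s)-z(t))g)_x}&=G(t)-G(t+s)\\
&\quad-\ip{\psi(t+s)-\psi(t),(z(t)g)_x}=O(s),
\end{align*}
since $(z(t)g)_x\in H^3$. We divide by $\sqrt s$ and let $s\to0$ along a sequence for which $s^{-1/2}(z(t+s)-z(t))\to\sigma_j$. We find $\ip{\psi(t),(\sigma_jg)_x}=0$. This holds for almost every $t$, hence for all $t$ by continuity. So $\mathcal N$ is stable under $g\mapsto(\sigma_jg)_x$, and $\mathcal V\subset\mathcal N$. By \eqref{H2}, $\psi$ vanishes on $[0,1]\times\mathcal O$.

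{\bf Step 3: unique continuation for BO.} We argue as in \cite{KPV}. By \eqref{adj}, $\mathcal H\psi_{xx}=0$ on $(0,1)\times\mathcal O$. So $\mathcal H\psi(t)$ is affine on $\mathcal O$ for each $t$. The function
$$
\omega\mapsto\frac1\pi\int_{\R\setminus\mathcal O}\frac{\psi(t,x)}{\omega-x}\,dx
$$
is holomorphic on the connected set $(\mathbb C\setminus\R)\cup\mathcal O$, and it equals $\mathcal H\psi(t)$ on $\mathcal O$. It is therefore affine. It tends to $0$ as $\omega\to i\infty$, so it is zero. Its jump across the real axis is a non-zero multiple of $\psi(t)$, and thus $\psi(t)=0$.

{\bf Step 4: unique continuation for KdV.} We use the following case of a theorem of Saut and Scheurer \cite{SS}. If $\psi\in L^2(t_1,t_2;H^3_{loc})$ solves $\psi_t+\psi_{xxx}+r_1\psi_x+r_0\psi=0$ with bounded $r_0,r_1$, and vanishes on $(t_1,t_2)\times\mathcal O$, then $\psi=0$ on $(t_1,t_2)\times\R$.

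We have to check the regularity. We may assume that $0\in\mathcal O$. The equation is local, so $\psi1_{\{x<0\}}$ is also a solution. The function $y=e^x\psi1_{\{x<0\}}$ belongs to $C([0,1];L^2)$ and satisfies
$$
y_t+y_{xxx}-3y_{xx}=-(3+u)y_x+(1+\alpha+u)y .
$$
Let $j\in\{0,1,2\}$. If $y\in L^2_{loc}((0,1);H^j)$, then the right-hand side is in $L^2_{loc}((0,1);H^{j-1})$, because $u$ is bounded in $H^2$. The energy estimate for the parabolic operator on the left then gives $y\in L^2_{loc}((0,1);H^{j+1})$. After three steps, $y\in L^2_{loc}((0,1);H^3)$. The function $\psi1_{\{x>0\}}$ is treated in the same way after the change of variables $(t,x)\mapsto(1-t,-x)$. So the theorem applies, and $\psi=0$.

In both cases $\psi_1=0$.
\end{proof}

\head{Conclusion}
Let $\Pi_n$ be orthogonal projections of finite rank which increase to the identity of $L^2$. Unit vectors $y_0^n$ with $\Pi_ny_0^n=0$ tend weakly to $0$. So Lemma \ref{weak}, with $w^n=u$ and $g^n=0$, gives
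$$
\limsup_n\norm{\mathcal J(1-\Pi_n)}\le e^{-\alpha}.
$$
Fix $\Pi=\Pi_n$ such that $\norm{\mathcal J(1-\Pi)}<e^{-3\alpha/4}$. By Lemma \ref{dense}, we can define $\Lambda=\Lambda\Pi$ on a basis of the range of $\Pi$ so that $\norm{\mathcal J\Pi+\mathcal A\Lambda}$ is as small as we wish. We choose $\Lambda$ such that
\begin{equation}\label{contr}
\norm{\mathcal J+\mathcal A\Lambda}\le e^{-3\alpha/4}.
\end{equation}

Suppose that no $\varrho$ has the property stated in Proposition \ref{FP}. Then the inequality fails along sequences $u_0^n\ne\tilde u_0^n$ in $B$, both tending to $\bar u_0$ in $L^2$, and $z^n\to\bar z$ in $\Omega$. Let $u^n$ and $\tilde u^n$ be the solutions with data $(u_0^n,z^n)$ and $(\tilde u_0^n,z^n+h[\Lambda(\tilde u_0^n-u_0^n)])$. By Lemma \ref{stab} and interpolation, they exist on $[0,1]$ for large $n$ and converge to $u$ in $C([0,1];H^{7/4})$. The normalized difference
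$$
y^n=\frac{\tilde u^n-u^n}{\norm{\tilde u_0^n-u_0^n}}
$$
solves \eqref{lin} exactly, with $w^n=\frac12(u^n+\tilde u^n)$ and $g^n=\sum_j(\Lambda y_0^n)_j\sigma_j$. Along a subsequence, $y_0^n$ converges weakly to some $y_0$ with $\norm{y_0}\le1$. Since $\Lambda$ has finite rank, $g^n$ converges strongly. By Lemma \ref{weak} and \eqref{contr},
$$
\lim_n\norm{y^n(1)}^2=\norm{(\mathcal J+\mathcal A\Lambda)y_0}^2+e^{-2\alpha}(1-\norm{y_0}^2)\le e^{-3\alpha/2}.
$$
This contradicts $\norm{y^n(1)}^2>e^{-\alpha}$, and Proposition \ref{FP} is proved.

\section{Proof of Lemma \ref{ex}}

Translations, dilations and multiplication by a non-zero constant preserve \eqref{H2}, with the interval moved accordingly. So it is enough to treat one profile of each kind. For $\kappa\in\{0,2\}$ we set
$$
m(y)=(1+y^2)^{-1/2}\big(\log(e+y^2)\big)^{-\kappa},\qquad x(y)=\int_0^ym .
$$
The map $y\mapsto x(y)$ is a diffeomorphism of $\R$ onto an interval $\mathcal O$. We define $\sigma(x(y))=m(y)$, and $\sigma=0$ outside $\mathcal O$.

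If $\kappa=0$, then $y=\sinh x$, $\mathcal O=\R$ and $\sigma=1/\cosh$. If $\kappa=2$, then $\mathcal O$ is bounded. Consider the functions whose $j$-th derivative in $y$ is, for each $j$, bounded by a constant times $(1+|y|)^{-1-j}$ times a power of $\log(e+y^2)$. This class contains $m$ and is stable under $\partial_x=m^{-1}\partial_y$. So all the derivatives of $\sigma$ tend to $0$ at the ends of $\mathcal O$, and $\sigma$ is smooth on $\R$.

Let $g_0=\sigma$ and $g_{n+1}=(\sigma g_n)_x$. Since $\sigma\partial_x=\partial_y$, we have $\sigma g_n=\partial_y^n(m^2)$. Let $\psi\in L^2$ be orthogonal to all the $g_n$, and let $\Psi(y)=\psi(x(y))$. Then $\int\Psi^2m\,dy<\infty$ and
$$
\int\Psi\,\partial_y^n(m^2)\,dy=0,\qquad n\ge0 .
$$
The function $m^2$ is holomorphic in the strip $|\mathrm{Im}\,y|<1$. For real $y$ and $|\mathrm{Im}\,s|\le1/2$, it satisfies $|m^2(y+s)|\le C(1+|s|)^Cm^2(y)$. Therefore $s\mapsto\int\Psi(y)m^2(y+s)\,dy$ is holomorphic near the real axis. All its derivatives vanish at $0$, so it is identically zero.

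The function $\tau\mapsto(1+\tau)^{-1}(\log(e+\tau))^{-2\kappa}$ is completely monotone and tends to $0$ at infinity. By Bernstein's theorem, $m^2(y)=\int e^{-\lambda y^2}d\mu(\lambda)$ for a probability measure $\mu$ on $(0,\infty)$. So the Fourier transform of $m^2$ is positive and smooth outside the origin. Consequently, every function whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$ can be written as $\int\varphi(s)m^2(\cdot+s)\,ds$, with $\varphi$ in the Schwartz class. By Fubini's theorem, $\Psi$ annihilates all such functions. Hence $\widehat\Psi$ is supported at the origin and $\Psi$ is a polynomial. It is constant because $\int\Psi^2m<\infty$, and it is zero because $\int\Psi m^2=0$. Thus $\psi=0$ on $\mathcal O$.

\end{document}
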